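\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\mathrm{e}}\newcommand{\eps}{\varepsilon}
\newcommand{\AK}{\mathcal{AK}^\infty}
\newcommand{\Diff}{\mathrm{Diff}^\infty}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Distributionally uniquely ergodic diffeomorphisms\\ and the Euler characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A smooth diffeomorphism is \emph{distributionally uniquely ergodic} (DUE) if its invariant distributions form a one-dimensional space. We prove that a closed connected manifold of dimension other than three supports a DUE diffeomorphism if and only if its Euler characteristic vanishes. We also prove that every closed connected manifold with a locally free circle action, for instance $S^3$, supports a volume-preserving DUE diffeomorphism. These results extend the examples found by Avila, Fayad and Kocsard on products of a circle with certain homogeneous spaces.
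\end{abstract}

\section{Introduction}

A $C^\infty$ diffeomorphism $f$ of a closed manifold $M$ acts on smooth functions by composition, and hence on distributions by duality. The distributions it fixes are the continuous linear obstructions to solving the cohomological equation
\[
 u\circ f-u=\phi .
\]
An invariant probability measure always provides one such obstruction. When all the others are multiples of it, $f$ is called \emph{distributionally uniquely ergodic} (DUE). This is much stronger than unique ergodicity.

Minimal translations of tori are DUE, and so are minimal smooth circle diffeomorphisms \cite{AvK}. Forni \cite{For} conjectured that DUE systems exist only on tori, and this holds for homogeneous flows \cite{FFRH}. Avila, Fayad and Kocsard \cite{AFK} disproved the conjecture. They constructed DUE skew-products on $\T\times P$, where $P$ is a compact nilmanifold or a homogeneous space of a compact Lie group. Karaliolios \cite{Kar1,Kar2} later obtained DUE cocycles on such products, with a torus as first factor, over Diophantine translations. All the examples we know of live on manifolds with a circle factor.

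Our main result determines which manifolds support DUE diffeomorphisms, in every dimension but one.

\begin{thmA}
Let $M$ be a closed connected manifold of positive dimension $d\neq3$. Then $M$ supports a DUE diffeomorphism if and only if $\chi(M)=0$. In that case there are DUE diffeomorphisms arbitrarily $C^\infty$-close to the identity.
\end{thmA}

In particular, no symmetry of $M$ is needed. The theorem applies to every closed manifold of odd dimension $d\geq5$, including the hyperbolic ones, which have no non-trivial circle action.

The maps of Theorem A are not claimed to be minimal or to preserve a volume. Both properties can be obtained under the hypothesis that Fathi and Herman \cite{FH} used to construct uniquely ergodic diffeomorphisms.

\begin{thmB}
Let $M$ be a closed connected manifold with a smooth locally free circle action, and let $\mu$ be an invariant smooth volume. Then $M$ supports DUE diffeomorphisms that preserve $\mu$. These diffeomorphisms are minimal.
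\end{thmB}

Theorem B covers the manifolds of \cite{AFK}, all odd-dimensional spheres and all principal circle bundles. In dimension three we do not obtain a complete answer. There, DUE diffeomorphisms exist on the manifolds of Theorem B and on all torus bundles over the circle (see \S\ref{sec:low}), but we do not know whether they exist on a closed hyperbolic $3$-manifold.

Like \cite{AFK}, we use the approximation by conjugation method of Anosov and Katok \cite{AK}, in the Baire category form of \cite{FH}. The difference in Theorem A is that the approximating maps are rotations only on a solid torus. On the rest of $M$ they drift along a Lyapunov function, whose construction is a refinement of Asimov's round handle decompositions \cite{As}. Such a drift produces wandering sets, and these produce many invariant distributions. The main difficulty is to remove them. We do so by inserting small boxes, reminiscent of Wilson's plugs \cite{Wil}, in which orbits are slowed down and brought into resonance.

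\section{Preliminaries and Notations}

\subsection{Manifolds and maps}

From now on $M$ is a closed connected smooth manifold of dimension $d\geq1$, not necessarily orientable. All functions and maps are $C^\infty$. The group $\Diff(M)$ carries the $C^\infty$ topology, for which it is completely metrizable. The time-one map of a vector field $V$ is denoted by $\exp V$.

We write $\T=\R/\Z$ and $\e(x)=e^{2\pi ix}$. The open ball of radius $\rho$ about $0$ in $\R^{d-1}$ is $B_\rho$. On $\T\times\R^{d-1}$ we use coordinates $(\theta,y)$ and put $R_\alpha(\theta,y)=(\theta+\alpha,y)$.

\subsection{Coboundaries and distributions}

A \emph{coboundary} for $f\in\Diff(M)$ is a function $u\circ f-u$ with $u\in C^\infty(M)$. We measure the distance to the coboundaries by the seminorms
\[
 D_r(\phi,f):=\inf_{u\in C^\infty(M)}\norm{\phi-(u\circ f-u)}_{C^r}.
\]
They are non-decreasing in $r$ and upper semicontinuous in $f$. For $h\in\Diff(M)$ they satisfy
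\begin{equation}\label{eq:conj}
 D_r(\phi,hfh^{-1})\leq C(h,r)\,D_r(\phi\circ h,f).
\end{equation}

The following criterion is the one used in \cite{AFK}, except that the invariant measure is not prescribed.

\begin{proposition}\label{pro:baire}
Let $\mathcal A\subset\Diff(M)$ be closed. Suppose that for every real $\phi\in C^\infty(M)$, every $r$ and every $\eps>0$ the set
\[
 \{f\in\mathcal A : D_r(\phi-c,f)<\eps\text{ for some }c\in\R\}
\]
is dense in $\mathcal A$. Then the DUE diffeomorphisms are residual in $\mathcal A$.
\end{proposition}

\begin{proof}
These sets are open. Intersect them over all $r$, all rational $\eps$ and a countable dense set of real functions $\phi$, and let $f$ belong to the intersection. An $f$-invariant distribution $T$ has some finite order $r$. If $T(1)=0$, then $|T(\phi)|\leq C D_r(\phi-c,f)$ for all $c$, and so $T=0$. Thus $T\mapsto T(1)$ is injective on the space of invariant distributions. That space contains a probability measure.
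\end{proof}

We shall also use a standard consequence of Fourier series. If $(S_t)_{t\in\T}$ is a smooth circle action, $\alpha$ is Diophantine and $\phi$ has zero mean on every orbit, then $\phi=u\circ S_\alpha-u$ for a smooth $u$.

\subsection{Periodic points vs.\ DUE}

Fuller \cite{Ful} proved that every homeomorphism of a closed manifold with $\chi\neq0$ has a periodic point. Hence the ``only if'' part of Theorem A follows from the next result.

\begin{proposition}\label{pro:periodic}
A DUE diffeomorphism has no periodic points.
\end{proposition}

\begin{proof}
Let $O$ be the orbit of a point $x_0$ of period $n$, and let $\nu$ be the invariant probability measure on $O$. It suffices to find an invariant distribution $T\neq0$ with $T(1)=0$.

Suppose first that $Df^n(x_0)$ has an eigenvalue $\lambda$ of modulus one. Let $E_k$ be the finite-dimensional space of distributions of order at most $k$ that are supported at $x_0$ and vanish on constants. The map $f^n_\star$ acts on $E_2/E_1$ as the symmetric square of the complexification of $Df^n(x_0)$, so it has the eigenvalue $\lambda\bar\lambda=1$. It therefore fixes some $T_0\in E_2\setminus\{0\}$, and we take $T=\sum_{j=0}^{n-1}f^j_\star T_0$.

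Otherwise $O$ is hyperbolic. Then there are a neighbourhood $N\neq M$ of $O$ and constants $C>0$, $\kappa\in(0,1)$ such that
\begin{equation}\label{eq:hyp}
 x,f(x),\dots,f^k(x)\in N\ \Longrightarrow\ \dist(f^j(x),O)\leq C(\kappa^j+\kappa^{k-j})\quad(0\leq j\leq k).
\end{equation}
Fix $x\notin N$, let $c_k\geq1$ be the number of $j\in[-k,k]$ with $f^j(x)\notin N$, and put
\[
 \phi^*:=\frac1n\sum_{j=0}^{n-1}\phi\circ f^j-\int\phi\,d\nu,\qquad
 T_k(\phi):=\frac1{c_k}\sum_{|j|\leq k}\phi^*(f^j(x)).
\]
The function $\phi^*$ vanishes on $O$, so $|\phi^*|\leq C'\norm{\phi}_{C^1}\dist(\cdot,O)$. The points $f^j(x)\in N$ with $|j|\leq k$ form at most $c_k+1$ orbit segments, and by \eqref{eq:hyp} each segment contributes $O(\norm\phi_{C^1})$ to the sum. Hence $(T_k)$ is bounded in the dual of $C^1(M)$. Let $T$ be a weak limit point.

Clearly $T(1)=0$. If $\phi\geq0$ vanishes on $O$ and $\phi\geq1$ outside $N$, then $T_k(\phi)\geq1/n$, so $T\neq0$. Finally,
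\[
 T_k(\phi\circ f)-T_k(\phi)=c_k^{-1}\big(\phi^*(f^{k+1}(x))-\phi^*(f^{-k}(x))\big).
\]
This tends to zero if $c_k\to\infty$. It also does if $(c_k)$ is bounded, because then $f^j(x)\to O$ as $|j|\to\infty$ by \eqref{eq:hyp}. So $T$ is invariant.
\end{proof}

\section{Proof of Theorem A: general strategy}\label{sec:strategy}

On the circle, irrational rotations are DUE. So we assume $d\geq2$ from now on.

\subsection{Round pairs}

A \emph{round pair} $(L,U)$ consists of a function $L\colon M\to\R$ and an open set $U\subset M$, identified with $\T\times\R^{d-1}$ by a diffeomorphism, such that
\begin{itemize}
\item on $U$, the function $L$ does not depend on $\theta$;
\item every critical point of $L$ lies in $U$.
\end{itemize}
We call $U$ the \emph{core}. After rescaling $y$, we always assume that the critical points lie in $\T\times B_1$. Then $(L,\T\times B_\rho)$ is again a round pair for every $\rho\geq1$, once $B_\rho$ is identified with $\R^{d-1}$.

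The topological part of Theorem A is the following statement, proved in \S\ref{sec:round}.

\begin{theorem}\label{thm:round}
If $\chi(M)=0$ and $d\neq3$, then $M$ has a round pair.
\end{theorem}

\subsection{The Anosov--Katok space}

A diffeomorphism $f$ is \emph{adapted} to the round pair $(L,U)$, with \emph{angle} $\alpha$, if
\[
 L\circ f\geq L\ \text{ on }M,\qquad f=R_\alpha\ \text{ on }U.
\]
We call $f$ \emph{admissible} if it is adapted to some round pair, and we let $\AK(M)$ be the closure of the set of admissible diffeomorphisms. Conjugates of admissible maps are admissible. If $M$ has a round pair, the identity is admissible.

The angle can be varied freely. Fix $\omega\in C_c^\infty(\R^{d-1})$ equal to $1$ on $B_3$. Let $\varrho_t$ be the diffeomorphism given by $(\theta,y)\mapsto(\theta+t\omega(y),y)$ on $U$ and by the identity elsewhere. Then
\begin{equation}\label{eq:angle}
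 f_t:=f\circ\varrho_t
\end{equation}
is adapted to $(L,\T\times B_3)$ with angle $\alpha+t$, and $f_t\to f$ as $t\to0$.

Theorem A follows from Proposition~\ref{pro:periodic}, Theorem~\ref{thm:round} and

\begin{theorem}\label{thm:generic}
If $M$ has a round pair, then the DUE diffeomorphisms are residual in $\AK(M)$.
\end{theorem}

The proof rests on two lemmas. The first deals with the core and the second with its complement.

\begin{lemma}\label{lem:core}
Let $f$ be adapted to $(L,U)$ with angle $p/q$, and let $\phi$ be a real function. Then there are $\phi'$ arbitrarily $C^\infty$-close to $\phi$, $c\in\R$, and $h\in\Diff(M)$ commuting with $f$, such that $\phi'\circ h-c$ has zero mean on $\T\times\{y\}$ for every $y\in B_3$.
\end{lemma}

\begin{proof}
Adding a small function to $\phi$, we get $\phi'$ with $\int_\T\partial_\theta\phi'(\theta,0)\sin(2\pi q\theta)\,d\theta\neq0$. This integral is $\partial_tG(0,0)$, where
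\[
 G(t,y):=\int_\T\phi'(\theta+t\sin(2\pi q\theta),y)\,d\theta .
\]
Put $c=G(0,0)$. By the implicit function theorem there is $t\in C_c^\infty(\R^{d-1})$ with $2\pi q|t|<1$ and $G(t(y),y)=c$ for $y$ in some ball $B_\rho$. Let $k$ be a compactly supported diffeomorphism of $\R^{d-1}$ with $k(B_3)\subset B_\rho$. Define
\[
 h(\theta,y):=\big(\theta+t(k(y))\sin(2\pi q\theta),\,k(y)\big)
\]
on $U$, and $h=\mathrm{id}$ elsewhere. This diffeomorphism commutes with $R_{1/q}$ on $U$, and hence with $f$.
\end{proof}

\begin{lemma}\label{lem:main}
Let $f$ be adapted to $(L,U)$, and let $\psi\in C^\infty(M)$ vanish on $U$. For every $r$ and every $\eps>0$ there are admissible diffeomorphisms $g$, arbitrarily $C^\infty$-close to $f$, with $D_r(\psi,g)<\eps$.
\end{lemma}

Lemma~\ref{lem:main} is proved in \S\ref{sec:wandering}.

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
We check the hypothesis of Proposition~\ref{pro:baire} for given $\phi,r,\eps$. By \eqref{eq:angle}, it is enough to approximate an admissible $f$ with rational angle $p/q$. Take $\phi',c,h$ from Lemma~\ref{lem:core}, with $\norm{\phi-\phi'}_{C^r}<\eps/2$.

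Choose a small $t$ such that $p/q+t$ is Diophantine. Solving the cohomological equation on $\T\times B_3$ and cutting off the solution, we find $u\in C^\infty(M)$ such that
\[
 \psi:=\phi'\circ h-c-(u\circ f_t-u)
\]
vanishes on $\T\times B_2$. Since $f_t$ is adapted to $(L,\T\times B_2)$, Lemma~\ref{lem:main} gives admissible $g_n\to f_t$ with $D_r(\psi,g_n)\to0$. Therefore
\[
 D_r(\phi'\circ h-c,g_n)\leq D_r(\psi,g_n)+\norm{u\circ f_t-u\circ g_n}_{C^r}\longrightarrow0 .
\]
By \eqref{eq:conj}, $D_r(\phi-c,hg_nh^{-1})<\eps$ for large $n$. The maps $hg_nh^{-1}$ are admissible and converge to $hf_th^{-1}$, which tends to $hfh^{-1}=f$ as $t\to0$.
\end{proof}

\section{The cohomological equation off the core}\label{sec:wandering}

\subsection{Absorbing boxes}

We begin with a local construction on $\T\times\R^{d-2}\times\R$, with coordinates $(\theta,w,z)$. When $d=2$ the variable $w$ is absent. We fix a rational number $p/q$ and put $R=R_{p/q}$.

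\begin{lemma}\label{lem:box}
For every $r\geq1$ there is $C_r\geq1$ with the following property. Let $0<a<1/10$ and $\eps>0$, and let $\xi$ be a function with compact support in $\{|w|<2,\ 0<z<1\}$. Then there are a vector field $V$ and a function $u$ with compact support in $\{|w|<2,\ 0\leq z\leq4\}$ such that:
\begin{enumerate}[(i)]
\item $V$ is a combination of $\partial_\theta$ and $\partial_z$ with positive $\partial_z$-component;
\item $V=a\partial_z$ outside $\{|w|\leq3,\ 2\leq z\leq5\}$, and $\norm V_{C^r}\leq C_ra$;
\item the map $g:=R\circ\exp V$ satisfies $\norm{u\circ g-u-\xi}_{C^r}<\eps$.
\end{enumerate}
\end{lemma}

The obstruction to solving $u\circ g-u=\xi$ is the sum of $\xi$ along the orbits. We split this sum into finitely many invariant functions. For each of them we arrange a region where the drift is very slow and the function has bounded derivatives. There it can be cut off at almost no cost.

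\begin{proof}
\emph{Step 1: the obstruction.} Let $g_0(\theta,w,z)=(\theta+p/q,w,z+a)$. Let $H_0(z)$ be a function equal to $0$ for $z\leq0$ and to $1$ for $z\geq1$. Put
\[
 \Xi:=\sum_{n\in\Z}\xi\circ g_0^n,\qquad u_0:=\sum_{n\geq1}\xi\circ g_0^{-n}-H_0\Xi .
\]
Then $\Xi$ is $g_0$-invariant, $u_0$ has compact support in $\{|w|<2,\ 0\leq z\leq1\}$, and
\begin{equation}\label{eq:u0}
 u_0\circ g_0-u_0=\xi-(H_0\circ g_0-H_0)\,\Xi .
\end{equation}
For each $w$, the function $\Xi$ descends to the torus $(\T\times\R)/g_0$. Truncating its Fourier series, we get a finite sum $\Xi'$ of terms
\begin{equation}\label{eq:mode}
 A(w)\,\e(k\theta+\nu z/a),\qquad k\in\Z,\quad kp/q+\nu\in\Z,\quad A\in C_c^\infty(\{|w|<2\}),
\end{equation}
such that
\begin{equation}\label{eq:trunc}
 \norm{(H_0\circ g_0-H_0)(\Xi-\Xi')}_{C^r}<\eps/2 .
\end{equation}

\emph{Step 2: rewriting the modes.} Let $m$ be a large integer. In each term \eqref{eq:mode} with $\nu\neq0$, write
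\[
 \e(k\theta)=\e((k+qm)\theta)\,\big(\cos(2\pi qm\theta)-i\sin(2\pi qm\theta)\big).
\]
A real $1/q$-periodic function $G$ with $|G|\leq1$ equals $\e(\nu F)+\e(-\nu F)$, where $F=(2\pi\nu)^{-1}\arccos(G/2)$ is smooth, real and $1/q$-periodic. Applying this to the cosine and to the sine, we obtain
\begin{equation}\label{eq:modes}
 \Xi'=\sum_{i=1}^NA_i(w)\,\e\big(j_i\theta+\nu_i(z/a+F_i(\theta))\big).
\end{equation}
Here $N$ does not depend on $m$, the $F_i$ are real and $1/q$-periodic, $j_i\in\Z$, and $j_ip/q+\nu_i\in\Z$. Moreover
\[
 \nu_i=j_i\beta_i,\qquad\text{where }\beta_i\to0\text{ as }m\to\infty .
\]
The terms with $\nu=0$ are left unchanged, with $F_i=0$ and $\beta_i=0$.

\emph{Step 3: the vector field.} Choose disjoint open intervals
\[
 I_1<J_1<I_2<J_2<\dots<I_N<J_N
\]
in $(3,4)$. Choose $\rho_i\in C_c^\infty(I_i)$ with integral one, and $\kappa_i\in C_c^\infty(J_i)$ equal to $1$ on an open interval $J_i'$. Put $\beta(z):=\sum_i\beta_i\kappa_i(z)$, and fix $m$ so large that $\norm\beta_{C^r}\leq a$.

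Let $\delta>0$ be small. The function $b(z):=\delta^{-1}\int_{-\infty}^z\beta$ takes a constant value $b_i$ on $I_i$. With $F_0:=0$, define $\sigma$ by
\[
 \frac1{\sigma(\theta,z)}:=\frac1\delta+\sum_{i=1}^N\rho_i(z)\,(F_{i-1}-F_i)(\theta-b_i).
\]
The sum depends on $\delta$ only through translations in $\theta$. Hence, for small $\delta$, we have $\sigma>0$ and $\norm\sigma_{C^r}=O(\delta)$.

Fix once and for all a function $\eta(w,z)=\eta_1(w)\eta_2(z)$ with values in $[0,1]$, supported in $\{|w|<3,\ 2<z<5\}$, with $\eta_1=1$ for $|w|\leq2$ and $\eta_2=1$ on $[3,4]$. Put
\[
 V:=(1-\eta)\,a\,\partial_z+\eta\,(\sigma\partial_z+\beta\partial_\theta).
\]
For small $\delta$, properties (i) and (ii) hold with a constant $C_r$ that depends only on $r$ and $\eta$. Note that $V$ commutes with $R$.

\emph{Step 4: the resonances.} We now work in $\{|w|<2\}$. Since $\sigma=\delta$ on the support of $\beta$, the function $\Theta:=\theta-b(z)$ satisfies $V\Theta=0$. Let $\tau$ be the solution of $V\tau=1$ that equals $z/a$ for $z\leq2$. Then $\Theta\circ g=\Theta+p/q$ and $\tau\circ g=\tau+1$. So the functions
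\[
 v_i:=A_i(w)\,\e\big(j_i\Theta+\nu_i(\tau+F_i(\Theta))\big)
\]
are $g$-invariant. By \eqref{eq:modes}, their sum equals $\Xi'$ for $z\leq2$.

In the coordinates $(\Theta,w,z)$ we have $V=\sigma\partial_z$ for $3\leq z\leq4$, and $\tau$ is constant on $\{z=3\}$. Integrating $1/\sigma$, we find that for $z\in J_i$
\[
 \tau=\mathrm{const}+\frac z\delta+\sum_{l\leq i}(F_{l-1}-F_l)(\Theta)=\mathrm{const}+\frac z\delta-F_i(\Theta).
\]
For $z\in J_i'$ we also have $\Theta=\theta-\beta_iz/\delta+\mathrm{const}$. Since $\nu_i=j_i\beta_i$, the terms in $z/\delta$ cancel, and
\begin{equation}\label{eq:res}
 v_i=\lambda_i\,A_i(w)\,\e(j_i\theta)\quad\text{for }z\in J_i',
\end{equation}
where $\lambda_i$ is a constant of modulus one.

\emph{Step 5: the transfer function.} Let $H_i(z)$ be a function, independent of $\delta$, that goes from $0$ to $1$ and whose derivative has compact support in $J_i'$. Put
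\[
 u:=u_0+\sum_{i=1}^N(H_0-H_i)\,v_i .
\]
This function has the required support. We have $u_0\circ g=u_0\circ g_0$ and $H_0\circ g=H_0\circ g_0$. So \eqref{eq:u0} and the invariance of the $v_i$ give
\[
 u\circ g-u-\xi=(H_0\circ g_0-H_0)(\Xi'-\Xi)-\sum_{i=1}^N(H_i\circ g-H_i)\,v_i .
\]
For small $\delta$ and $|w|<2$, the function $H_i\circ g-H_i$ equals $H_i(z+\delta)-H_i(z)$ and is supported in $\{z\in J_i'\}$. By \eqref{eq:res}, the last sum therefore has $C^r$-norm $O(\delta)$. Together with \eqref{eq:trunc}, this proves (iii).
\end{proof}

\subsection{Proof of Lemma~\ref{lem:main}}

By \eqref{eq:angle}, after shrinking and renormalizing the core, we may assume that $f$ has a rational angle $p/q$. Since $r$ may be increased, it is enough to find $g$ arbitrarily $C^r$-close to $f$, with $r\geq1$.

\emph{The drift.} Let $K=\T\times\overline{B_1}$. Take the gradient of $L$ for a metric that is a product on $\T\times B_5$, and multiply it by a suitable function. This gives a vector field $Y$ such that:
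\begin{itemize}
\item $Y=0$ on $K$, and $YL>0$ outside $K$;
\item on $\T\times B_5$, the field $Y$ is tangent to $B_5$ and independent of $\theta$;
\item $YL=1$ for $2\leq|y|\leq4$.
\end{itemize}

\emph{The boxes.} By compactness there are finitely many charts $\{|w|<4\}\times J_i$, $1\leq i\leq k$, in the shell $\{2<|y|<4\}$, with coordinates $(w,z)$ in which $L=z$ and $Y=\partial_z$, and numbers $z_i\in J_i$, such that the sets
\[
 O_i:=\{|w|<1,\ z\in J_i,\ z<z_i\}
\]
cover the sphere $\{|y|=3\}$. Choose pairwise disjoint compact intervals $I_i\subset J_i\cap(z_i,\infty)$ of positive length, and renumber so that $I_1<\dots<I_k$.

In the $i$th chart, rescale $z$ affinely so that $I_i$ becomes $[-1,6]$. Then $Y=c_i\partial_z$ with $c_i>0$. Using the coordinates $(\theta,w,z)$, define
\begin{align*}
 P_i&:=\{|w|\leq3,\ -1\leq z\leq6\},& P_i'&:=\{|w|\leq3,\ 2\leq z\leq5\},\\
 E_i&:=\{|w|<1,\ \tfrac14<z<\tfrac34\},& E_i^+&:=\{|w|<2,\ 0<z<1\}.
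\end{align*}
The values of $L$ on $P_i$ are smaller than its values on $P_{i+1}$.

Let $a>0$ be small. Let $\mathcal V$ be the set of vector fields that equal $aY$ outside $\bigcup_iP_i'$ and that satisfy (i) and (ii) of Lemma~\ref{lem:box} on each $P_i$, with $c_ia$ in place of $a$. For $V\in\mathcal V$ put
\[
 g_V:=f\circ\exp V .
\]
Then $g_V$ is adapted to $(L,\T\times B_1)$, and $g_V\to f$ in the $C^r$ topology as $a\to0$, uniformly in $V$. Moreover $L\circ g_V>L$ outside $K$, so every forward orbit of $g_V$ converges to $K$.

\emph{Every orbit enters a box.} We claim that if $a$ is small and $V\in\mathcal V$, then the forward $g_V$-orbit of any point outside $U$ meets $E_1\cup\dots\cup E_k$. Indeed, the orbit enters $\T\times B_3$. When it first does so, its $y$-coordinate is within $O(a)$ of the sphere $\{|y|=3\}$, and so lies in some $O_i$. The map $f$ does not change $y$, and in the shell the $y$-component of $V$ is a positive multiple of $Y$. So while the orbit stays in the $i$th chart, $w$ is constant and $z$ increases by steps of size $O(a)$. The orbit must leave the chart, because it converges to $K$, and on its way it meets $E_i$.

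We fix such an $a$, with $c_ia<1/10$ for all $i$.

\emph{Absorbing $\psi$ one box at a time.} We choose $V$ on $P_1,P_2,\dots$ in turn. Let $\mathcal V_j$ be the set of fields in $\mathcal V$ that agree with the choices made on $P_1,\dots,P_{j-1}$. At the same time we construct functions $\psi_j$, $1\leq j\leq k+1$, such that for every $V\in\mathcal V_j$:
\begin{enumerate}[(a)]
\item $D_r(\psi-\psi_j,g_V)\leq(j-1)\eps/2k$;
\item the forward $g_V$-orbit of each point of $\supp\psi_j$ meets $\bigcup_{j\leq i\leq k}E_i$.
\end{enumerate}
We start with $\psi_1=\psi$. For $j=k+1$, condition (b) forces $\psi_{k+1}=0$, and then (a) proves the lemma.

Suppose that $\psi_j$ has been constructed, with $j\leq k$. The fields in $\mathcal V_j$ coincide wherever $L$ is smaller than its minimum on $P_j'$. Since $L$ does not decrease along orbits, \emph{the orbit segments that end in $E_j^+$ are the same for all the maps $g_V$, $V\in\mathcal V_j$}. Let $g$ be one of these maps, and let $W$ be the interior of the set of points whose forward $g$-orbit misses $E_j$.

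The open sets $W$ and $g^{-n}(E_j^+)$, $n\geq0$, cover $\supp\psi_j$. To see this, suppose that the orbit of $x\in\supp\psi_j$ misses $E_j^+$. By (b) it meets some $E_i$ with $i>j$, say at time $n$. Nearby orbits miss $E_j$ up to time $n$ by continuity, and after time $n$ because $L$ is too large. So $x\in W$.

A partition of unity now gives a finite decomposition
\[
 \psi_j=\psi_{j+1}+\sum_n\xi_n,\qquad
 \supp\psi_{j+1}\subset W\cap\supp\psi_j,\quad\supp\xi_n\subset g^{-n}(E_j^+).
\]
For every $V\in\mathcal V_j$, the forward $g_V$-orbits of points of $W$ miss $E_j$. So $\psi_{j+1}$ satisfies (b).

The function $\xi:=\sum_n\xi_n\circ g^{-n}$ has compact support in $E_j^+$. For every $V\in\mathcal V_j$ it equals $\sum_n\xi_n\circ g_V^{-n}$, so $\psi_j-\psi_{j+1}-\xi$ is a coboundary for $g_V$. We choose $V$ on $P_j$ by applying Lemma~\ref{lem:box} to $\xi$. The function $u$ of that lemma extends by zero to $M$, and $u\circ g_V-u$ depends only on $V|_{P_j}$. Thus we can ensure that $D_r(\xi,g_V)\leq\eps/2k$ for all $V\in\mathcal V_{j+1}$. This gives (a) and completes the induction.\qed

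\section{Construction of round pairs}\label{sec:round}

\subsection{A criterion, and low dimensions}\label{sec:low}

\begin{lemma}\label{lem:crit}
Suppose that the critical points of $L\colon M\to\R$ lie in a connected open set $W$ with a free circle action that preserves $L$. Then $M$ has a round pair.
\end{lemma}

\begin{proof}
After a small invariant perturbation with compact support in $W$, the function induced by $L$ on the connected manifold $W/\T$ has finitely many critical points. They lie in an open set diffeomorphic to $\R^{d-1}$, over which the bundle $W\to W/\T$ is trivial.
\end{proof}

Suppose that $M$ fibres over $\R/\Z$ with fibre $\T^{d-1}$. The lemma applies to $L=\cos2\pi t$, where $t$ is the coordinate on the base, and to $W=\T^{d-1}\times(-\frac14,\frac34)$. This covers the torus and the Klein bottle, and so proves Theorem~\ref{thm:round} for $d=2$. It also covers torus bundles in dimension three.

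On the other hand, a round pair yields a round handle decomposition, and by Morgan \cite{Mor} a prime orientable $3$-manifold with such a decomposition is a graph manifold. So Theorem~\ref{thm:round} is false for $d=3$.

\subsection{Three lemmas on Morse functions}

From here until the end of \S\ref{sec:round} we assume $d\geq4$. A non-degenerate critical point will be called a \emph{Morse point}. It is \emph{even} or \emph{odd} according to its index.

In a chart with coordinates $(\zeta,y)\in\C\times\R^{d-2}$, the \emph{rotations} are the maps $(\zeta,y)\mapsto(\e(t)\zeta,y)$, and the \emph{axis} is $\{\zeta=0\}$. A \emph{spinning disc} for $L$ is an embedded closed $2$-disc $\Delta$ in such a chart with the following properties: $\Delta$ is invariant under the rotations, $L$ is invariant near $\Delta$, and $\Delta$ meets the axis only at its centre, which is a regular point of $L$.

The first lemma changes the index of a Morse point by two.

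\begin{lemma}\label{lem:flip}
Suppose that $L=L(x)\pm|\zeta|^2+Q(y)$ in a chart centred at $x$, with $Q$ a non-degenerate quadratic form. Then $L$ can be modified in an arbitrarily small neighbourhood of $x$, without changing it on the axis, so that:
\begin{enumerate}[(i)]
\item $L=L(x)\mp|\zeta|^2+Q(y)$ near $x$;
\item the new critical points form one non-degenerate critical circle;
\item this circle bounds a spinning disc, whose centre is any prescribed point of the axis near $x$ and different from $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\lambda\in C_c^\infty([0,\infty))$ with $\lambda(t)=2t$ near $0$, such that $\lambda'=1$ at exactly one point $t_0$, and $\lambda''(t_0)<0$. Let $\omega(y)$ be a function with small support, equal to $1$ near $0$. Replace $L$ by
\[
 L\mp\eps\,\omega(y)\lambda(|\zeta|^2/\eps).
\]
If $\eps$ is small, the $y$-derivative vanishes only for $y=0$. There the critical points are $\zeta=0$ and the circle $|\zeta|^2=\eps t_0$. For small $y_0\neq0$, the circle bounds the spinning disc $\{y=(1-|\zeta|^2/\eps t_0)\,y_0,\ |\zeta|^2\leq\eps t_0\}$.
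\end{proof}

The second lemma provides arcs along which $L$ is monotone.

\begin{lemma}\label{lem:arcs}
Suppose that the critical set of $L$ consists of a non-degenerate circle of minima, a non-degenerate circle of maxima, and Morse points with distinct values and indices in $[1,d-1]$. Suppose that the points of index $1$ lie below those of index $d-1$. Then any two regular points on different levels are joined by an arc on which $L$ has non-vanishing derivative.
\end{lemma}

\begin{proof}
We first show that the regular part of every non-extremal level is connected. The levels near the minimum are $S^{d-2}$-bundles over the circle, and so are connected. Consider a Morse point of index $k\leq d-2$. The regular part of its level is diffeomorphic to the complement of a sphere of codimension $d-k\geq2$ in a level just below, and to a dense subset of a level just above. So connectedness propagates upwards until the first point of index $d-1$. In the same way it propagates downwards from the maximum until the highest point of index $1$. These two ranges contain all levels.

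Now fix a regular point $x$, and consider the regular points that can be reached from $x$ along an arc on which $L$ has positive derivative. If one point of a level can be reached, then all its regular points can: slide the end of the arc along a path in the level, using a flow box. The reachable levels therefore form a non-empty, open and closed subset of $(L(x),\max L)$.
\end{proof}

The third lemma is the classical cancellation of a local minimum with a point of index one.

\begin{lemma}\label{lem:cancel}
Let $\gamma\colon[0,1]\to M$ be an embedded arc and $\ell=L\circ\gamma$. Suppose that $\ell'$ vanishes only at two points $0<s_1<s_2<1$, and that $\ell(0)<\ell(s_2)$. Suppose that near $\gamma(s_1)$ and $\gamma(s_2)$ there are coordinates $(s,x)\in\R\times\R^{d-1}$ in which $\gamma(s)=(s,0)$ and, respectively,
\[
 L=\ell(s_1)-(s-s_1)^2+|x|^2,\qquad L=\ell(s_2)+(s-s_2)^2+|x|^2 .
\]
Then $L$ can be modified in an arbitrarily small neighbourhood of $\gamma$ so that it has no critical points there.
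\end{lemma}

\begin{proof}
Extend the two charts to a tubular neighbourhood $(s,x)$ of $\gamma$, reflecting one $x$-coordinate if necessary. On each branch where $\ell'\neq0$, replace $s$ by $\ell^{-1}(L-|x|^2)$. This changes nothing in the two given charts, and it yields coordinates near $\gamma$ in which $L=\ell(s)+|x|^2$.

Since $\ell(0)<\ell(s)$ for $s>0$, there is $\tilde\ell\leq\ell$ with $\tilde\ell'>0$ and $\tilde\ell=\ell$ near $0$ and $1$. Let $\omega$ be a non-increasing function on $[0,\infty)$ with small support, equal to $1$ near $0$. The function
\[
 \ell(s)+|x|^2+\omega(|x|^2)\big(\tilde\ell(s)-\ell(s)\big)
\]
has derivative at least $1$ with respect to $|x|^2$, and it equals $\tilde\ell$ on $\{x=0\}$. So it has no critical points.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:round} for $d\geq4$}

We use two standard facts from \cite[\S4 and \S8]{Mil}. First, $M$ has a Morse function with exactly one local minimum and one local maximum, whose critical values are distinct and ordered by index. Second, there is $F\colon\R\times\R^{d-1}\to\R$, equal to the first coordinate outside a compact set, whose only critical points are a Morse point of index $2$ and a higher Morse point of index $3$.

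\emph{Step 1: rounding the extrema.} Start with such a Morse function $L$ on $M$, and apply Lemma~\ref{lem:flip} at its minimum and at its maximum. They become Morse points of indices $2$ and $d-2$, and the new circles are the sets of minima and maxima. So Lemma~\ref{lem:arcs} applies to $L$. The parities of the indices have not changed. As $\chi(M)=0$, there are $n$ even and $n$ odd Morse points, for some $n$.

\emph{Step 2: pairing the Morse points.} By Lemma~\ref{lem:arcs} there are $n$ monotone arcs that start below all the Morse points and end above all of them. By general position they can be taken disjoint from each other and from the two spinning discs. Along them choose disjoint flow boxes $J\times\R^{d-1}$, with coordinates $(t,x)$ in which $L=t$, where the open interval $J$ contains the values of all the Morse points.

In each box replace $L$ by $\kappa(F(\kappa^{-1}(t),x))$, where $\kappa\colon\R\to J$ is an increasing diffeomorphism. We choose $\kappa$ so that the new point of index $2$ is below all the old Morse points, the new point of index $3$ is above all of them, and all the values are distinct. Lemma~\ref{lem:arcs} still applies.

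Match each old odd point with a new point of index $2$, and each old even point with a new point of index $3$. The Morse points are now divided into pairs $(x_-,x_+)$, with $x_-$ even, $x_+$ odd and $L(x_-)<L(x_+)$.

\emph{Step 3: cancelling the pairs.} In Morse charts, choose a coordinate line through $x_+$ on which $L$ has a maximum, and a coordinate line through $x_-$ on which $L$ has a minimum. This is possible because the indices lie in $[1,d-1]$. In both charts, the number of negative squares among the other $d-1$ coordinates is even.

By Lemma~\ref{lem:arcs} there is an arc $\gamma$ that starts below the level of $x_-$, rises to $x_+$, descends to $x_-$ and then rises slightly. It passes through $x_\pm$ along the chosen lines, and $L$ has non-vanishing derivative along it elsewhere. By general position, the arcs of all the pairs are embedded and disjoint from each other and from the two spinning discs.

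Apply Lemma~\ref{lem:flip} repeatedly at $x_\pm$, in smaller and smaller neighbourhoods, to turn the negative squares transverse to $\gamma$ into positive ones, two at a time. Each time $\gamma$ lies locally in the axis, so $L\circ\gamma$ does not change. The axis has dimension $d-2\geq2$, so we can place the centre of the new spinning disc off $\gamma$. The disc is then disjoint from all the arcs and from the previous discs.

Now Lemma~\ref{lem:cancel} removes all the pairs, by modifications away from the discs. The critical set of the resulting function $L$ is the union of the boundaries of disjoint spinning discs $\Delta_1,\dots,\Delta_m$.

\emph{Step 4: connecting the discs.} At the centre $o_i$ of $\Delta_i$, the differential $dL$ vanishes on the $\zeta$-plane, so it does not vanish on the axis. Choose an embedded closed curve $\Gamma$ through all the centres that meets the discs nowhere else. Near $o_i$ we take it to be a straight segment in the axis on which $dL(\Gamma')\neq0$. By general position, $dL(\Gamma')$ vanishes at only finitely many points. All points of $\Gamma$ are regular for $L$.

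Along $\Gamma$ we choose vector fields $e_1,e_2\in\ker dL$ such that $\Gamma',e_1,e_2$ are independent, and such that $e_1,e_2$ are the coordinate fields of $\zeta$ near each $o_i$. This is possible because $\ker dL$ has rank $d-1\geq3$. Indeed, we first choose $e_1,e_2$ near the centres and near the finitely many zeros of $dL(\Gamma')$. Elsewhere it suffices that $e_1,e_2$ be independent, and the space of $2$-frames in $\R^{d-1}$ is connected.

Take a metric that is Euclidean in the given charts near the centres, and in which $e_1,e_2$ are orthonormal and normal to $\Gamma$. Rotate the plane spanned by $e_1,e_2$ in the normal bundle of $\Gamma$, fixing its orthogonal complement. Through the exponential map this gives a circle action near $\Gamma$, which agrees with the given rotations near each $o_i$.

Let $\bar L$ be the average of $L$ under this action. Since $dL(e_1)=dL(e_2)=0$, we have $\bar L-L=O(\dist(\cdot,\Gamma)^2)$. Moreover $\bar L=L$ near the centres. Replace $L$ by $L+\omega_\eps(\bar L-L)$, where $\omega_\eps$ equals $1$ near $\Gamma$, is supported in the $\eps$-neighbourhood of $\Gamma$, and has derivative $O(1/\eps)$. This change is $O(\eps)$ in the $C^1$-norm. For small $\eps$ it creates no critical points and does not affect $L$ near the discs.

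The local actions now combine into a circle action that preserves $L$ on a connected neighbourhood of $\Gamma\cup\bigcup_i\Delta_i$. Its fixed set has codimension two and contains no critical point, and the action is free elsewhere. Lemma~\ref{lem:crit} applies to the complement of the fixed set in this neighbourhood.\qed

\section{The conservative case}

Let $(S_t)_{t\in\T}$ be a locally free action on $M$ preserving a smooth positive density $\mu$ of total mass one. As before, $d\geq2$. We write $\bar\phi:=\int_\T\phi\circ S_t\,dt$ and define
\[
 \AK_\mu(S):=\overline{\{hS_\alpha h^{-1} : \alpha\in\T,\ h\in\Diff(M),\ h^*\mu=\mu\}} .
\]
A uniquely ergodic map whose invariant measure has full support is minimal. So Theorem B follows from

\begin{theorem}\label{thm:cons}
The DUE diffeomorphisms are residual in $\AK_\mu(S)$.
\end{theorem}

\subsection{Balancing a function on all orbits}

We recall Moser's argument \cite{Mos}. Let $\rho_0,\rho_1$ be positive functions on a connected manifold that agree outside a compact set and satisfy $\int(\rho_0-\rho_1)\,d\mu=0$. There is a compactly supported vector field $Z$ with $\operatorname{div}_\mu Z=\rho_0-\rho_1$. For any such $Z$, the time-dependent field $Z/((1-t)\rho_0+t\rho_1)$ generates an isotopy whose time-one map pulls $\rho_1\mu$ back to $\rho_0\mu$.

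\begin{lemma}\label{lem:balance}
Let $\phi$ be a real function with $\int\phi\,d\mu=0$ that has $0$ as a regular value. Then there is a $\mu$-preserving diffeomorphism $H$, isotopic to the identity, with $\overline{\phi\circ H}\equiv0$.
\end{lemma}

\begin{proof}
\emph{Step 1: spreading the nodal domains.} This step uses a device from \cite{FH}. There is a finite union $\Sigma$ of disjoint closed $(d-1)$-discs, transverse to the orbits, that meets every orbit. To construct it, take finitely many transverse discs that together meet every orbit, and treat them in turn. An orbit meets the discs already treated in a finite set. So the next disc is covered by finitely many small transverse discs, each of which is moved off the previous ones by $S_t$ for an interval of small times $t$. Use a different time for each small disc.

The set $\{\phi\neq0\}$ has finitely many components, say $n$. For distinct small times $t_1,\dots,t_n$, the sets $S_{t_i}(\Sigma)$ are disjoint. By shrinking and moving their discs, we find $h_1$ isotopic to the identity that sends $S_{t_i}(\Sigma)$ into the $i$th component. Write $h_1^*(\phi\mu)=\phi_1\mu$. Then $\int\phi_1\,d\mu=0$, and each component $\Omega_1,\dots,\Omega_n$ of $\{\phi_1\neq0\}$ meets every orbit.

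\emph{Step 2: redistributing the mass.} Choose $\omega_i\in C_c^\infty(\Omega_i)$ with $\omega_i\geq0$ and $\bar\omega_i\equiv1$. To do so, take a function that is positive somewhere on every orbit and divide it by its average. For small $\delta>0$, choose $\eta\colon M\to(0,1]$ equal to $1$ near $\{\phi_1=0\}$, with $|\eta\phi_1|\leq\delta$. Put
\[
 m_i:=\int_{\Omega_i}(1-\eta)\phi_1\,d\mu,\qquad
 \phi_2:=\eta\phi_1+\sum_{i=1}^nm_i\omega_i-\Big(\overline{\eta\phi_1}-\int\eta\phi_1\,d\mu\Big)\omega_1 .
\]
Since $\sum_im_i=-\int\eta\phi_1\,d\mu$, we have $\bar\phi_2\equiv0$. The term in parentheses is invariant and has integral zero, so $\phi_1$ and $\phi_2$ have the same integral over each $\Omega_i$.

That term is bounded by $2\delta$, while $m_i\to\int_{\Omega_i}\phi_1\,d\mu\neq0$ as $\delta\to0$. So for small $\delta$ the functions $\phi_1$ and $\phi_2$ have the same sign on each $\Omega_i$. They also agree near $\{\phi_1=0\}$. Moser's argument in each $\Omega_i$ gives $h_2$ isotopic to the identity with $h_2^*(\phi_1\mu)=\phi_2\mu$. Thus $h:=h_1\circ h_2$ satisfies $h^*(\phi\mu)=\phi_2\mu$.

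\emph{Step 3: restoring the volume.} Write $h^*\mu=J\mu$. Moser's argument, with $Z$ averaged over the action, gives $k_1$ commuting with $S$ such that $k_1^*(\bar J\mu)=\mu$. Let $X$ generate $S$ and put $v=\int_0^1t\,(\bar J-J)\circ S_t\,dt$. Then $\operatorname{div}_\mu(vX)=Xv=\bar J-J$. So Moser's argument with $Z=vX$ gives $k_2$ preserving every orbit such that $k_2^*(J\mu)=\bar J\mu$.

The map $k:=k_2\circ k_1$ permutes the orbits, and $H:=h\circ k$ preserves $\mu$ and is isotopic to the identity. If $G$ is an invariant function, then so is $G\circ k^{-1}$, and therefore
\[
 \int G\,(\phi\circ H)\,d\mu=\int(G\circ k^{-1})\,\phi_2\,d\mu=\int(G\circ k^{-1})\,\bar\phi_2\,d\mu=0 .
\]
Taking $G=\overline{\phi\circ H}$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cons}}

The action has finitely many isotropy groups, all finite. So for every large prime $q$, the map $S_{1/q}$ generates a free action of $\Z/q\Z$. The fractions $p/q$ with such $q$ are dense in $\T$. By Proposition~\ref{pro:baire} and \eqref{eq:conj}, it is enough to prove the following. Given such a fraction and a real $\phi$ with $\int\phi\,d\mu=0$, there are $\phi'$ arbitrarily close to $\phi$ and $f\in\AK_\mu(S)$ arbitrarily close to $S_{p/q}$ such that $\phi'$ is a coboundary for $f$.

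The quotient $N=M/\langle S_{1/q}\rangle$ is a closed connected manifold. It inherits a volume and a locally free circle action. The average of $\phi$ over $\langle S_{1/q}\rangle$ is a function $\phi_0$ on $N$ with integral zero. If $\phi_0\equiv0$, we take $\phi'=\phi$ and $H=\mathrm{id}$ below.

Otherwise, choose $\omega\in C^\infty(N)$ with integral one, supported in $\{\phi_0\neq0\}$. If $t$ is a small regular value of $\phi_0$, then $\phi_0':=\phi_0+t(\omega-1)$ has integral zero and has $0$ as a regular value. Let $\phi'$ be the sum of $\phi$ and the lift of $t(\omega-1)$. Apply Lemma~\ref{lem:balance} to $\phi_0'$ on $N$, and lift the resulting isotopy to $M$.

In both cases we get a $\mu$-preserving $H\in\Diff(M)$ that commutes with $S_{1/q}$ and satisfies $\overline{\phi'\circ H}\equiv0$. Hence $\phi'$ is a coboundary for $HS_\alpha H^{-1}$ whenever $\alpha$ is Diophantine. As $\alpha\to p/q$, these maps converge to $HS_{p/q}H^{-1}=S_{p/q}$.\qed

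\end{document}
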